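# Random maps on non-orientable surfaces of large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider uniform bipartite quadrangulations with $n$ faces of the sphere with $h$ cross-caps, where $h\to\infty$ and $h/n$ stays away from $1$. We count them up to a factor $e^{o(h)}$. For $h$ proportional to $n$, we show that their local limit is the hyperbolic planar quadrangulation known from the orientable case. We also find the asymptotics of their typical distance, radius and diameter. The proofs use Miermont's encoding of quadrangulations with several delayed sources, which allows one to trade non-orientability for additional sources.

**Keywords.** Random maps, non-orientable surfaces, large genus, asymptotic enumeration, local limits.

**MSC.** 60C05; 05C30; 05C10

## 1 Introduction

### 1.1 Motivation

Rooted maps on a fixed surface, orientable or not, were counted asymptotically by Bender and Canfield [1]. When the genus grows with the size, progress is recent and concerns orientable surfaces. Budzinski and Louf [7] proved the conjecture of Benjamini and Curien that triangulations with genus proportional to their size converge locally to hyperbolic planar triangulations, and they estimated their number. They extended the local limit to bipartite maps in [8]. Budzinski, Chapuy and Louf [6] showed that distances in these triangulations are logarithmic, and Lions [18] found the constant for typical distances. Most of this work rests on recurrences coming from the KP hierarchy, although [17] proves the local limit without them.

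For non-orientable surfaces the known recurrences [3] are much more involved. Large genus has been studied after first letting the size go to infinity [9, 16]. To our knowledge, the number of maps, their local limit and their distances have remained open when both parameters grow. We answer these three questions for bipartite quadrangulations.

Our tool is the bijection of Miermont [19], which encodes a quadrangulation with $k$ sources and delays by a labelled map with $k$ faces. It extends the case $k=1$ treated in [13], and was carried over to all surfaces by Chapuy and Dołęga [12].

We use it twice. First, twisting the edges of a labelled map changes the number of faces but does not affect the labels. Non-orientable quadrangulations with one source can therefore be compared with orientable ones carrying any number of sources, and the cost of an extra source is the number of its possible delays. This gives the enumeration (Section 4). Second, deleting an edge from a one-face map may create a second source. Counting its delays gives an exponential bound on the labels (Section 5). The local limit and the distances follow in Section 6.

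### 1.2 Maps and parameters

A map is a graph cellularly embedded in a closed connected surface, up to homeomorphism. It is rooted at a flag, that is, a side of a half-edge. Its Euler genus is $h=2-\chi$.

Let $Q_h(n)$ be the number of rooted bipartite quadrangulations with $n$ faces and Euler genus $h$. They have $n+2-h$ vertices. Superscripts $+$ and $-$ restrict a count to orientable and non-orientable surfaces. By Tutte's bijection, the same numbers count all rooted maps with $n$ edges.

For $\omega>0$, set
$$s=\frac{\cosh\omega-1}{\cosh\omega+2},\qquad z=\frac{1-s^2}{12},\qquad \vartheta=1-\frac{\omega}{\sinh\omega}\cdot\frac{2\cosh\omega+1}{\cosh\omega+2}.\tag{1}$$
Each of these parameters determines the others: $\vartheta$ increases from $0$ to $1$ (see Section 4.1), and $\vartheta\sim\omega^4/45$ as $\omega\to0$.

Throughout, $(n,h)$ runs along a sequence with
$$h\to\infty,\qquad \limsup h/n<1.$$
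Unless they are used as free variables, the parameters (1) are those for which $\vartheta=h/n$. Constants $c,C>0$ may depend on an upper bound for $\omega$.

### 1.3 Main results

**Theorem 1.** *We have*
$$Q_h^-(n)=n^{-5/2}\,z^{-n}\Big(\frac{n-h}{e\,\omega}\Big)^{h}e^{o(h)},\qquad \frac{Q^-_h(n-1)}{Q^-_h(n)}=z+o(1).$$
*For even $h$, $Q_h^-(n)=2^h\,Q_h^+(n)\,e^{o(h)}$.*

Let $\mathbf q_{n,h}$ be uniform among the quadrangulations counted by $Q^-_h(n)$. By [8], when $h$ is even and $h/n\to\vartheta\in(0,1)$, its orientable counterpart converges locally to a one-ended infinite planar quadrangulation $\mathbb Q_\vartheta$.

**Theorem 2.** *If $h/n\to\vartheta\in(0,1)$, then $\mathbf q_{n,h}$ converges in distribution to $\mathbb Q_\vartheta$ for the local topology.*

**Theorem 3.** *Let $L=\omega^{-1}\log h$, and let $x,y$ be independent uniform vertices of $\mathbf q_{n,h}$. In probability,*
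$$\frac{d(x,y)}{L}\to1,\qquad \frac{\min_u\max_w d(u,w)}{L}\to2,\qquad \frac{\operatorname{diam}\mathbf q_{n,h}}{L}\to3 .$$

**Comments.**

**1.** Theorems 1 and 3 allow $h$ to grow arbitrarily slowly. When $h=o(n)$, we have $L\sim(n/45h)^{1/4}\log h$. The factor $3$ is the one conjectured in [6] for orientable triangulations.

**2.** No recurrence for non-orientable maps is used. We do use the orientable recurrence of Carrell and Chapuy [10].

**3.** We do not identify the factor $e^{o(h)}$, and we treat neither triangulations nor the regime $h/n\to1$.

## 2 Delayed tessellations on a general surface

A *height function* on a bipartite quadrangulation $\mathbf q$ is an integer function $\ell$ on the vertices, up to an additive constant, that changes by exactly $1$ along each edge. Its local minima $x_1,\dots,x_k$ are the *sources*, and the values $\ell(x_i)$ are the *delays*. For an edge $e$, let $\ell(e)$ and $d(x,e)$ denote the larger of the values at its endpoints. Then
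$$\ell(e)=\min_i\big(\ell(x_i)+d(x_i,e)\big),\qquad |\ell(x_i)-\ell(x_j)|<d(x_i,x_j)\quad(i\ne j).\tag{2}$$

In each face, draw two disjoint arcs pairing edges with the same label. In a face with labels $j-1,j,j-1,j$, pair the edges that meet at a low corner. These arcs form the *level curves* of $(\mathbf q,\ell)$.

A *labelled map* has integer labels on its vertices, up to an additive constant, differing by at most $1$ along edges. Its level curves of level $j$ are those boundary components of a thin neighbourhood of the subgraph induced by $\{\ell\ge j\}$ that run through a corner with label $j$. The *excursion* of a corner $c$ is the maximal interval of its face that contains $c$ and on which $\ell\ge\ell(c)$.

**Proposition 1.** *On every surface there is a bijection between*

- *quadrangulations $\mathbf q$ with $n$ faces, with a height function with $k$ sources and a direction on each level curve, and*
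- *labelled maps $\mathbf m$ with $n$ edges and $k$ faces, with a direction on each level curve.*

*It preserves the level curves and the automorphisms, and has the following properties.*

*(a) The vertices of $\mathbf m$ are the non-sources, and each face $f_i$ contains one source $x_i$. Corners of $\mathbf m$ correspond to edges of $\mathbf q$ with the same label. If $e$ lies in $f_i$, then $\ell(e)=\ell(x_i)+d(x_i,e)$.*

*(b) The edge at a corner $c$ goes to one of the two corners bounding the excursion of $c$, the same one for all corners of label $\ell(c)$ in that excursion. If the excursion is the whole face, the edge goes to the source.*

This is due to [19] when the directions come from an orientation of the surface, and to [12] with directions fixed by an exploration. Level curves are taken from Bettinelli [2]. We need the symmetric form above, so we check it.

**Proof.** Given $\mathbf m$, put a source in each face, with label one less than the minimum of the face. Draw the edges in (b) in the direction of the level curves. They do not cross, since excursions are nested.

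Each side of an edge of $\mathbf m$ now bounds its own region. If the endpoints have equal labels, both regions are triangles. Otherwise a level curve crosses the edge, and the regions are a digon on the side from which it arrives and a quadrangle on the other side. Erasing $\mathbf m$ leaves a quadrangulation satisfying (a). From it, $\mathbf m$ is recovered as follows. In a face $j-1,j,j-1,j$, join the two high corners. In a face $j-2,j-1,j,j-1$, double the edge through which the curve of level $j$ enters.

Conversely, apply this rule to any $(\mathbf q,\ell)$ with directed curves. Around a non-source, exactly one new edge lies between two consecutive descending edges. Each region of the superposition is entered by a curve through exactly one edge of $\mathbf q$. Following these edges backwards from region to region, the level never increases, and a cycle can only turn around a source. Hence the new edges form a map with one source per face and one edge of $\mathbf q$ per corner. The edges of $\mathbf q$ that a curve crosses between two successive new edges share their lower endpoint. This gives (b), so the two constructions are inverse. ∎

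We give each choice of directions the weight $2^{-\#\text{curves}}$. This couples the two uniform distributions, and shows that there are twice as many rooted pairs $(\mathbf q,\ell)$ as rooted maps $\mathbf m$. Following the edges in (b) downwards gives, for corners of one face,
$$d(c,c')\le\ell(c)+\ell(c')-2\min_{[c,c']}\ell+2.\tag{3}$$

The *rank* of a map is its number of edges, minus its number of vertices, plus one. With $k$ faces and rank $h$, the Euler genus is $h+1-k$. Let $\Lambda_{h,k}(n)$ count rooted labelled maps with $n$ edges, rank $h$ and $k$ faces, and let $U_h=\Lambda_{h,1}$. Then
$$2U_h(n)=(n+2-h)\,Q_h(n),\tag{4}$$
and likewise for orientable maps.

**Lemma 1.** *Among the rooted labelled maps with a given underlying labelled graph of rank $h$, and any number of faces, the proportion of orientable ones is $2^{-h}$.*

**Proof.** Number the half-edges and fix a spanning tree. The root flag orients all vertices along the tree. A map is then a rotation system together with a set of twisted edges among the $h$ remaining ones. It is orientable exactly when this set is empty. ∎

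## 3 Decomposition of labelled maps

### 3.1 Cores and chains

Removing leaves repeatedly gives the *core* $\mathbf c$, whose number of edges is always denoted by $r$. The core consists of *chains* joining its vertices of degree at least $3$. Replacing each chain by an edge gives the *kernel*. A core of rank $1$ is counted as a single chain.

The map is recovered by grafting a labelled tree in each of the $2r$ corners of its core. By the cycle lemma,
$$\Lambda_{h,k}(n)=\sum_{\mathbf c}b(n,r),\qquad b(n,r)=3^{n-r}\binom{2n}{n-r},$$
where the sum is over rooted cores with rank $h$ and $k$ faces. If a uniform map is rerooted at a uniform flag of its core, the core has law proportional to $b(n,r)$. Given the core, the forest is uniform among the $\frac rn b(n,r)$ possible ones.

Set $\tau=\frac{1-s}{3(1+s)}$, so that $\tau(1+2\cosh\omega)=1$. For every value of the parameters, $b(n,r)z^n/\tau^r$ is the probability that a binomial variable with parameters $2n$ and $(1+s)/2$ equals $n+r$. Hence
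$$b(n,r)\le Cn^{-1/2}z^{-n}\tau^re^{-c(r-sn)^2/n},\qquad \sum_nb(n,r)z^n=\tau^r/s.\tag{5}$$

We call $\tau^r$ the *weight* of a core. With weight $\tau$ per step, the walks from $0$ to $j$ with steps in $\{-1,0,1\}$ have total weight
$$G(j)=Be^{-\omega|j|},\qquad B=1/(2\tau\sinh\omega).$$
Those that hit $j$ only at their end have weight $e^{-\omega|j|}$. We have $s\asymp\omega^2$ and $B\asymp B-1\asymp1/\omega$. When $\vartheta=h/n$,
$$n\asymp h\omega^{-4},\qquad r_0:=sn\asymp h\omega^{-2}.$$

Let $\rho$ be the sum, over the chains of a core, of the difference between their extreme labels.

**Lemma 2.** *For $\lambda\le(1-\delta)\omega$, the rooted cores with rank $h\ge1$ and $k$ faces satisfy*
$$\sum\tau^re^{\lambda\rho}\le C_\delta^h\,h^{h+1-k}\,\omega^{4-5h}.$$

**Proof.** The walks from $0$ to $j$ that overshoot the interval between their endpoints by at least $u$ on a given side have weight $G(j)e^{-2\omega u}$. A chain with increment $j$ therefore contributes at most $C_\delta\omega^{-1}e^{-\delta\omega|j|}$. This settles the case $h=1$.

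Otherwise the kernel has $E\le3h-3$ edges and $E-h+1$ vertices. Summing the labels along a spanning tree gives at most $(C_\delta/\omega)^{2E-h}\le C_\delta^h\omega^{6-5h}$. Rooting costs a factor $r\le C_\delta\omega^{-2}(\tau'/\tau)^r$, where $\tau'$ corresponds to $(1-\delta/2)\omega$. We absorb it by running the argument at $\tau'$.

Finally, a kernel of Euler genus $\gamma$ is obtained from a plane tree by adding $\gamma$ possibly twisted edges, which gives a one-face map, and then non-crossing edges in that face. There are thus at most $C^hh^\gamma$ such kernels. ∎

### 3.2 Forests

**Lemma 3.** *Take a uniform one-face labelled map with given $n$, $h$ and $r$, either among all maps or among orientable ones. For $p\ge8$, the oscillation of $\ell$ over a given interval of $v$ corners has $L^p$ norm at most*
$$C\big(p^{3/4}v^{1/4}+p^{1/2}(vr/n)^{1/2}\big).$$

**Proof.** Condition on the unlabelled map, and reveal the labels along a path from $u$ to $w$. The uniform labelling is stochastically increasing in the revealed values and is translation covariant. The conditional expectation of $\ell(w)-\ell(u)$ therefore moves by at most $2$ at each step, as in [14]. By Azuma's inequality, $\|\ell(w)-\ell(u)\|_p\le C\sqrt{pD}$, where $D$ is the length of the path.

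Along the face, record $+1$ for a step away from the core and $-1$ for every other step. This is a uniform arrangement of $n-r$ up-steps and $n+r$ down-steps. Two corners $t$ steps apart are joined by a path of length at most twice the oscillation of this walk between them. By Hoeffding's inequality, $\|D\|_p\le C(\sqrt{pt}+tr/n)$. Dyadic chaining concludes. ∎

Let $P_z$ be the law giving a labelled plane tree $\mathbf t$ probability $z^{|\mathbf t|}/T$, where $T=2/(1+s)$ and the root has label $0$. A marked corner determines a path carrying two trees per step, and $zT^2=\tau$. Two marked corners determine three such paths. As $1-\tau(1+2\cosh\lambda)\asymp\omega^2$ for $|\lambda|\le(1-\delta)\omega$, we get in that range
$$E_z\sum_ce^{\lambda\ell(c)}\le C_\delta\omega^{-2},\qquad E_z\sum_{c,c'}e^{\lambda(\ell(c)-\ell(c'))}\le C_\delta\omega^{-6}.\tag{6}$$
By [4], with $\xi=e^{-\omega}$,
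$$P_z(\max\ell\ge a)=\frac{\xi^a(1-\xi)^2(1+\xi)}{(1-\xi^{a+1})(1-\xi^{a+2})}\ge c\,\omega^2e^{-\omega a}.\tag{7}$$

**Lemma 4.** *Suppose that $r^2\ge n$ and that $r/n$ stays away from $1$. Given the core, any $r$ of the $2r$ trees have joint density at most $C$ with respect to independent trees of law $P_{z_r}$, where $z_r$ corresponds to $s=r/n$.*

**Proof.** Let $Y_j$ be the total number of corners of $j$ independent trees. The density is a value of the mass function of $Y_r$, divided by $P(Y_{2r}=2n)$. We have $P(Y_j=t)=\frac jtP(S_t=-j)$, for a $\pm1$ walk $S$ with drift $-r/n$. Thus $P(Y_{2r}=2n)\ge crn^{-3/2}$, whereas for all $t$,
$$P(Y_r=t)\le Crt^{-3/2}e^{-c(r-tr/n)^2/t}\le Crn^{-3/2}.\qquad∎$$

## 4 Asymptotic enumeration

### 4.1 Orientable surfaces, one source

Write $D=z\partial_z$, and set
$$\Delta=\frac{s(s+2)}3,\qquad a=\frac{\sqrt\Delta}{2z},\qquad A=a-2\omega .$$
Direct computation gives $DA=-a$ and $\vartheta=A/a$. For bounded $\omega$ we have $A\asymp\omega^5$.

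We will see that $1-\Delta=\sum_{m\geq 1} p_mz^m$ with $p_m\ge0$. Hence $-D\log a$ is positive and increasing. Integrating from $z$ to $1/12$ gives $a>(-D\log a)A$, which says that $D\vartheta<0$. Consequently the minimum in
$$\Theta(n,h)=n^{-3/2}\,h!\,\min_{0<z<1/12}z^{-n}A^{-h}$$
is attained at $\vartheta=h/n$. There, $A=2h\omega/(n-h)$.

**Lemma 5.** *Let $\varepsilon>0$ and $g\ge1$.*

*(i) For every $z$, $\ \sum_nU^+_{2g}(n)z^n\le C_\varepsilon e^{\varepsilon g}s\,(2g)!\,A^{-2g}$.*

*(ii) If $2g/n$ stays away from $1$ and $g$ is large, $U^+_{2g}(n)\ge c_\varepsilon e^{-\varepsilon g}\Theta(n,2g)$.*

**Proof.** By (4) it suffices to treat $a_g(n)=(2n+1)Q^+_{2g}(n)$. Let $F_g=\sum_n a_g(n)z^n$. For $g\ge1$, Theorem 1 of [10] reads
$$\frac{2n+2}{2n+1}a_g(n)=\sum_{m\ge1}p_ma_g(n-m)+(2n-2)(2n-1)a_{g-1}(n-2)+6[z^{n-2}]\sum_{i=1}^{g-1}F_iF_{g-i},\tag{8}$$
where $\sum p_mz^m=8z+12z^2F_0$. Tutte's formula for $F_0$ shows that this series equals $1-\Delta$. We also use that $a_g(n)\asymp n^{(5g-3)/2}12^n$ for fixed $g$ and $n\ge2g$, by [1], and that $a_g(n)=0$ for $n<2g$.

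(i) We find constants $b_g$ with $F_g\le b_g(2g)!\,\Delta A^{-2g}$ for all $z$. For $g\le2$ they exist by the fixed-genus estimate. For $g\ge3$, (8) gives
$$\Delta F_g\le4z^2(1+C/g)D^2F_{g-1}+6z^2\sum_iF_iF_{g-i}.$$
Put $n_0=2(g-1)/\vartheta$ and $z'=ze^{2/n_0}$. Since $n^2\le n_0^2e^{2(n-n_0)/n_0}$, we have $D^2F_{g-1}(z)\le n_0^2e^{-2}F_{g-1}(z')$. Since $a$ decreases, $z'<1/12$ and $A(z')\ge(1-\frac1{g-1})A$. Moreover $\Delta(z')\le\Delta$ and $4z^2n_0^2/\Delta=4(g-1)^2/A^2$. We may therefore take
$$b_g=(1+C/g)b_{g-1}+\sum_{1\le i\le g/2}b_ib_{g-i}\binom{2g}{2i}^{-1}.$$

Comparison with a quadratic equation shows that $\kappa=\limsup b_g^{1/g}$ is finite. For small $\eta$, the terms with $i\le\eta g$ sum to $O(b_{g-1}/g^2)$. The others sum to at most $(\kappa+o(1))^g2^{-\eta g}$. Thus $\kappa\le\max(1,\kappa2^{-\eta})$, and $\kappa\le1$.

(ii) We compare (8) with an approximate solution, in the spirit of [15]. We prove by induction on $n$ that $a_g(n)\ge c_\varepsilon e^{-\varepsilon g}\Theta(n,2g)$ for all $n>2g\ge2g_0$, where $g_0=g_0(\varepsilon)$ is large. The case $g=g_0$ is the fixed-genus estimate.

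For $g>g_0$, drop the last sum in (8), insert the induction hypothesis, and divide by the bound to be proved. We need a total of at least $1+1/(2n+1)$. As $\Theta(n,2g)$ is a minimum, in each term we may bound it using the parameter $z$ that is optimal for that term.

Let $\vartheta=2g/n$, and let primes refer to $\vartheta'=(2g-2)/(n-2)$. Since $2z'A'=\vartheta'\sqrt{\Delta'}$, the term in $a_{g-1}$ contributes at least
$$e^\varepsilon\frac{(2n-2)(2n-1)}{2g(2g-1)}(z'A')^2\ge e^\varepsilon(1-2/g)\Delta'\ge(1+\varepsilon/2)\Delta .$$
This suffices if $\Delta\ge1-\varepsilon/8$.

Otherwise $\vartheta$ stays away from $1$. Then $z$ is a Lipschitz function of $\vartheta$, $\Delta^2\asymp\vartheta$, and $\sum mp_mz^m\le C/\Delta$. For $m\le M/\vartheta$, the $m$-th term of the first sum contributes at least $p_mz^m(1-CMm/n)$. These terms add up to at least
$$1-\Delta-C\Delta/M-CM\Delta/g.$$
Taking $M$ and then $g_0$ large, the total exceeds $1+\varepsilon\Delta/4\ge1+1/(2n+1)$. ∎

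### 4.2 Orientable surfaces, any number of sources

**Proposition 2.** *For $\varepsilon>0$, $h\ge1$ and bounded $\omega$, the rooted orientable cores of rank $h$, with any number of faces, have total weight at most $C_\varepsilon e^{\varepsilon h}\omega^4h!A^{-h}$.*

**Proof.** Let the number of faces be $p+1$, and fix a small $\delta$. By Lemma 2 we may assume that $h$ is large and that $p\le\delta h$. The case $p=0$ is Lemma 5(i) together with (5).

For $p\ge1$, apply Proposition 1 and number the sources. The pair $(\mathbf q,x_1)$ is encoded by a one-face map $\mathbf u$ of rank $h-p$. Let $R$ be the difference between its extreme labels. Each further source has at most $n$ positions. By (2), it has at most $R+1$ possible delays. Hence
$$(p+1)!\,\Lambda^+_{h,p+1}(n)\le\sum_{\mathbf u}\big(n(R+1)\big)^p .$$

Put $Y=p+\omega^4n+\omega^2r$. By Lemma 3, given $n$ and $r$, the mean of $(n(R+1))^p$ is at most $(C\omega^{-5}Y^2)^p$. With $t=cp/h$, we have $Y^{2p}\le(Ch)^{2p}e^{tY}$.

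Now multiply by $z^n$ and sum over $n$. By (5), the factor $e^{t(\omega^4n+\omega^2r)}$ amounts to lowering $s$ by a factor $1-O(t)$. In the bound of Lemma 5(i) this costs $e^{O(th)}=C^p$. The cores with $p+1$ faces thus have weight at most
$$C_\varepsilon e^{\varepsilon h}\,\frac{(Ch^2\omega^{-5})^p}{p!}\,\omega^4(h-p)!\,A^{p-h}\le C_\varepsilon e^{\varepsilon h}\,\omega^4h!A^{-h}\,(Ch/p)^p .$$
Finally, $(Ch/p)^p\le e^{\varepsilon h}$ when $\delta$ is small. ∎

### 4.3 Typical cores

Given a small $\eta>0$ and a constant $K$, call a core *good* if the following conditions hold.

- **(G1)** $|r-r_0|\le\eta r_0$.
- **(G2)** All but $2\eta r$ of its corners have their label in an interval $W$ of length at most $K/\omega$.
- **(G3)** Each chain has at most $\eta r_0$ edges. Each chain that is a bridge has a side with rank at most $\eta h$ and at most $\eta r_0$ edges.

**Proposition 3.** *For each $\eta$ there are $K$ and $c_\eta>0$ such that, for large $h$, the sum of $b(n,r)$ over the orientable cores of rank $h$ that are not good, with any number of faces, is at most $e^{-c_\eta h}\Theta(n,h)$.*

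By Lemma 1, the same holds over all surfaces with an extra factor $2^h$.

**Proof.** Condition (G1) follows from (5) and Proposition 2, since $r_0^2/n\asymp h$. Assume it from now on. By (5), it is enough to bound the weight of the remaining bad cores by $e^{-ch}\Omega$, where $\Omega=\omega^4h!A^{-h}$. Factors $e^{o(h)}$ are omitted below.

We use the following *tilt*. Let $\tau'$ correspond to $s/2$. Then $\tau'/\tau\ge e^{c\omega^2}$, while $\omega$, $B$ and $A$ change by bounded factors. If a part of the core has at least $\eta r_0/4$ edges, weighting it with $\tau'$ gains a factor $e^{-c\eta h}$. This costs $C^j$ when Proposition 2 is applied to that part in rank $j$.

*Proof of (G3).* Delete a marked chain. If it is not a bridge, the cores with such a marked chain have weight at most $Cr_0^2B\,\omega^4(h-1)!A^{1-h}$. This is $\Omega$ up to a polynomial in $h$, and tilting the chain concludes.

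If it is a bridge whose sides have ranks $j\le h-j$, the weight is at most
$$Cr_0\,\omega^{-2}\,\omega^8\,j!\,(h-j)!\,A^{-h},$$
which is $\Omega/\binom hj$ up to a polynomial in $h$. Fix $\eta'$ much smaller than $\eta$. The binomial coefficient suffices if $j\ge\eta'h$. Otherwise, tilt the chain and the side of rank $j$.

*Proof of (G2).* We count small cuts, as in [6]. By Lemma 2 we may assume that $\rho\le Mh/\omega$, for a large constant $M$.

If (G2) fails, there are at least $K/2\omega$ integer levels with more than $\eta r$ corners strictly on each side. At least half of these levels are visited by at most $\delta h$ chains, where $\delta=CM/K$. It therefore suffices to bound by $e^{-ch}\Omega/\omega$ the weight of cores marked with such a level, which we take to be $0$.

Let $q\le\delta h$ chains visit $0$. Cut each at its first and last visits. This gives a middle part, of total weight $B$, and two *legs*. A leg attached to a kernel vertex $u$ has weight $e^{-\omega|\ell(u)|}$. The kernel vertices with positive labels, with their uncut chains and their $q_+$ legs, form the upper part. The other kernel vertices form the lower part, with $q_-=2q-q_+$ legs. Number the legs of each part.

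We close each part into a core. Take a cycle whose root vertex has degree $2$ and label $0$. Attach the legs in order, on its left, at new vertices with labels in $[0,1/\omega]$. Make the legs and the arcs of the cycle into arbitrary nonempty chains. The result is a rooted core of some rank $h_\pm$, from which the part can be recovered, and $h_++h_-=h+q+1$.

Each new vertex, each arc and each leg multiplies the weight by at least $c/\omega$. By Proposition 2, the numbered parts thus have total weight at most
$$C^{q_\pm+1}\,\omega^{3q_\pm+5}\,h_\pm!\,A^{-h_\pm}.$$
There are at most $(2q)^q$ ways to pair the legs and $Cr_0$ ways to root the result, and we divide by the $q_+!\,q_-!$ numberings. Using $B\asymp1/\omega$ and $A\asymp\omega^5$, the marked cores have weight at most
$$\frac{C^q}{q!}\,\omega^3A^{-h}\,h_+!\,h_-!\ \le\ \frac\Omega\omega\Big(\frac{Ch}q\Big)^{q}\binom{h_++h_-}{h_+}^{-1},$$
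again up to a polynomial in $h$.

If both $h_\pm$ are at least $\eta'h$, the binomial coefficient gains $2^{-\eta'h}$. If one of them is smaller, that part and the middle parts together contain at least $\eta r/2$ edges. Tilting them gains $C^{\eta'h+q}e^{-c\eta h}$. For small $\eta'$, and then large $K$, either gain beats $(Ch/q)^q$. ∎

**Lemma 6.** *Let $K$ be large enough in terms of $\eta$. Given a good core, with probability at least $1-e^{-c_\eta h}$, all but $C\eta n$ corners of the whole map have their label within $K/\omega$ of $W$.*

**Proof.** By Lemma 4, applied to each half of the forest, we may treat the trees as independent. By (6), the mean number of corners farther from $W$ is at most $Cr\omega^{-2}(\eta+e^{-K/2})\le C\eta n$. The second bound in (6), at a slightly larger $z$, gives $E[|\mathbf t|^2e^{c\omega^4|\mathbf t|}]\le C\omega^{-6}$. Bernstein's inequality bounds the probability of an excess of $\eta n$ by $e^{-c\eta^2h}$. ∎

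### 4.4 Proof of Theorem 1

We show that
$$U_h(n)=2^h\,\Theta(n,h)\,e^{o(h)}.\tag{9}$$
The upper bound follows from Lemma 1, Proposition 2 and (5).

Let $h$ be even. Twisting an edge that separates two faces merges them. We can always choose this edge at the end of a chain, so $\Lambda_{h,k}(n)\le\binom{6h}{k-1}U_h(n)$. By Lemma 1,
$$2^hU_h^+(n)\le\sum_k\Lambda_{h,k}(n)\le U_h(n)\sum_{k\le\delta h}\binom{6h}{k-1}+\sum_{k>\delta h}\Lambda_{h,k}(n).$$
The last sum is at most $C^hh^{-\delta h}\Theta(n,h)$, by Lemma 2 and (5). Lemma 5(ii) now gives (9), as $\delta$ is arbitrary.

Next, suppose that (9) holds at $(n-1,h-1)$. By Proposition 3 and Lemma 6, with a fixed $\eta$, most maps counted there have at least $cn^2\omega$ pairs of distinct corners with equal labels. Such a pair can be joined by a new edge, twisted so that there is still one face. Rooting at the new edge, which lies in the core, gives
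$$c\,n\omega\,U_{h-1}(n-1)\le\sum_{\mathbf c}\frac rn\,b(n,r)\le\frac{2r_0}n\Big(U_h(n)+e^{-ch}2^h\Theta(n,h)\Big),\tag{10}$$
where (5) handles the cores with $r>2r_0$. Since $\Theta(n,h)\le C(n/\omega)\Theta(n-1,h-1)$, this proves (9) for odd $h$.

The core of a uniform one-face map is therefore good with probability at least $1-e^{-c_\eta h}$. In particular,
$$\frac{U_h(n-1)}{U_h(n)}=E\,\frac{b(n-1,r)}{b(n,r)}=E\,\frac{n^2-r^2}{6n(2n-1)}=z+o(1).\tag{11}$$
The same argument gives (11) for $U_h^+$ when $h$ is even. Together with (10), we obtain
$$U_{h-1}(n)\le C\,\frac{\omega^5}{h}\,U_h(n).\tag{12}$$

For even $h$, $U_h^+(n)=\Theta(n,h)e^{o(h)}$ by Lemma 5 and (5), so orientable maps form an exponentially small proportion of all maps. Theorem 1 follows from (4), (9), (11) and the value of $A$. ∎

From now on we may work with maps that are uniform over all surfaces of Euler genus $h$.

## 5 An exponential bound on labels

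Fix a small $\delta>0$, and set
$$\lambda=(1-2\delta)\omega,\qquad \phi(y)=\min(e^{\lambda y},h^4).$$
For a labelled map, let $\Phi$ be the average of $\phi(\ell(c)-\ell(c'))$ over all ordered pairs of corners. We write $\ell_*$ for the label of the root, and $\mathbf u$ for a uniform one-face map.

The next lemma uses two sources. The idea of deleting an edge and reading the result through the two-source bijection is due to Chapuy [11].

**Lemma 7.** *Let $\mathcal A$ be the set of maps counted by $U_h(n)$ in which deleting the root edge leaves a connected map with two faces, and at most $\eta n$ corners have label at least $\ell_*-2$. Then*
$$\sum_{\mathcal A}\sum_{c'}\phi(\ell_*-\ell(c'))\le C\eta\,n^3\,U_{h-2}(n-1)\,E_{n-1,h-2}\Phi(\mathbf u).$$

**Proof.** Deleting the root edge leaves a corner $c_i$ in each face $f_i$, with $|\ell(c_1)-\ell(c_2)|\le1$. Name the faces so that $c'\in f_1$. Up to bounded factors, it suffices to sum $\phi(\ell(c_1)-\ell(c'))$ over such configurations in which at most $\eta n$ corners have label at least $\ell(c_1)-1$.

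By Proposition 1, a configuration gives a quadrangulation with $n-1$ faces and Euler genus $h-2$, two sources $x_1,x_2$, and three edges $e_1,e_2,e'$. The summand is $\phi(d(x_1,e_1)-d(x_1,e'))$. The difference of the delays is determined by these data and by $\ell(c_1)-\ell(c_2)$, which has three possible values.

Fix everything except $e_2$, and let
$$\mathcal E=\{e:\ d(x_1,e)\ge d(x_1,e_1)-1\}.$$
By (2), $e_2\in\mathcal E$, and every $e\in\mathcal E$ with $d(x_2,e)\ge d(x_2,e_2)$ has label at least $\ell(c_1)-1$. So there are at most $\eta n$ such edges $e$. Applying this to an admissible $e_2$ closest to $x_2$ shows that there are at most $\eta n$ admissible $e_2$.

There are at most $n$ choices for $x_2$. The remaining sum over $(\mathbf q,x_1,e_1,e')$ is at most $Cn\,U_{h-2}(n-1)E_{n-1,h-2}\Phi(\mathbf u)$. ∎

**Proposition 4.** *We have $E\,\Phi(\mathbf u)\le C_\delta$.*

**Proof.** We take $\eta$ small in terms of $\delta$. Constants $C$ may depend on $\delta$, but not on $\eta$. Keep $\phi$ fixed, and let $m(n',h')=E_{n',h'}\Phi(\mathbf c)$, where $\mathbf c$ is the core. The estimates below hold at every $(n',h')$ within distance $\log^2h$ of $(n,h)$; we write them at $(n,h)$. Since $\phi\le h^4$, events of probability $e^{-c_\eta h}$ can be ignored.

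We have $\phi(y+y')\le\phi(y)e^{\lambda|y'|}$ and $\Phi\ge1/2$. Lemma 4 and (6) therefore give
$$E\,\Phi(\mathbf u)\le C\,m(n,h).\tag{13}$$

By rerooting invariance,
$$m(n,h)=\frac1{U_h(n)}\sum_{\mathbf c}\frac{b(n,r)}{2r}\sum_{c'\in\mathbf c}\phi(\ell_*-\ell(c')).$$
Take $K$ so large that $e^{-K}\le\eta$ and $K/\omega\ge3$. Call a label *high* if it is more than $2K/\omega$ above $W$, and *low* if it is more than $2K/\omega$ below $W$. The terms where $\ell_*$ is not high and $\ell(c')$ is not low contribute at most $e^{5K}$. Reversing the labels exchanges the two remaining cases. So it suffices to treat good cores with $\ell_*$ high. We distinguish three cases, according to the effect of deleting the chain that contains the root.

*Case 1: two faces appear.* Given the core, each tree has $n/r$ corners on average. By symmetry, on average at least half of them have a label at most that of the root of the tree. As $\phi$ is increasing, we may thus replace the average over $c'\in\mathbf c$ by twice the average over $c'\in\mathbf u$. By Lemma 6, we may assume that $\mathbf u\in\mathcal A$, with $C\eta$ in place of $\eta$. Lemma 7 and (11)–(13) bound the contribution by
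$$\frac{C\eta n^3}{r_0}\Big(\frac{\omega^5}h\Big)^2m(n-1,h-2)\le C\eta\,m(n-1,h-2).$$

In the other two cases we remove a part of the core, leaving a one-face core $\mathbf c'$ with $r'\ge(1-3\eta)r_0$ edges, by (G3). Let $\tau_+$ and $G_+$ correspond to $(1-\delta)\omega$. Since $b(n,r)/b(n,r-1)=\frac{n-r+1}{3(n+r)}$, we have
$$b(n,r)\le b(n,r')\,\tau_+^{\,r-r'}.$$

*Case 2: the core stays connected, with one face.* The chain runs from a corner $c_1$ of $\mathbf c'$, which we take as its root, through the label $y=\ell_*$, to a corner $c_2$. Since $y$ is high,
$$\sum_{c_2}G_+(y-\ell(c_2))\le C\eta r_0/\omega .$$
For $c'\in\mathbf c'$, we also have
$$\sum_yG_+(y-\ell(c_1))\,\phi(y-\ell(c'))\le C\omega^{-2}\phi(\ell(c_1)-\ell(c')).$$
By (12), these terms contribute at most $C\eta\,m(n,h-1)$.

If $c'$ lies on the chain, the chain is made of three walks. For given $c_1$ and $c_2$, their total weight, including the factor $\phi$, is at most $C\omega^{-5}$. These terms contribute at most $C/h$.

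*Case 3: the chain is a bridge.* Remove it together with its small side, of rank $j\le\eta h$. Root $\mathbf c'$ at the corner $c_0$ where it was attached. Let $\rho'$ be the value of $\rho$ for the small side, plus the label range of the bridge. The summand is at most $e^{\lambda\rho'}\phi(\ell(c_0)-\ell(c'))$ if $c'\in\mathbf c'$, and at most $e^{\lambda\rho'}$ otherwise.

By Lemma 2 and its proof, the removed parts, with the root on the bridge and the factor $e^{\lambda\rho'}$, have total $\tau_+$-weight at most $\omega^{-4}(Cj)^j\omega^{4-5j}$. By (12), the contribution is at most
$$\sum_{1\le j\le\eta h}(Cj/h)^j\,m(n,h-j).$$
The terms with $j\ge5$ sum to $O(1)$, because $m\le h^4$.

Altogether, for small $\eta$,
$$m(n,h)\le C_{\delta,\eta}+\tfrac12\max m(n',h'),$$
where the maximum is over $0\le n-n'\le1$ and $1\le h-h'\le4$. Iterate this $\lfloor\frac1{10}\log^2h\rfloor$ times and use $m\le h^4$. This bounds $m(n,h)$, and (13) concludes. ∎

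Case 3 does not use that $\ell_*$ is high. Applied with $\phi=1$, it shows that
$$P(\text{the root of the core lies on a bridge})=O(1/h).\tag{14}$$

## 6 Metric aspects

### 6.1 Proof of Theorem 2

We use peeling by edges [5]. Let $\mathbf e$ be a finite planar quadrangulation with $|\mathbf e|$ faces and one hole of perimeter $2p$. Write $\mathbf e\subset\mathbf q$ if $\mathbf q$ is obtained by gluing a quadrangulation with a general boundary into the hole. Let $W_p(n)$ count rooted bipartite quadrangulations with Euler genus $h$, $n$ inner faces and a boundary of length $2p$. Then $W_1=Q_h$, and
$$P(\mathbf e\subset\mathbf q)=W_p(n-|\mathbf e|)/Q_h(n).$$

Removing the root edge gives Tutte's equation
$$W_p(n)=W_{p+1}(n-1)+2\sum_{i=0}^{p-2}\sum_mw_i(m)\,W_{p-1-i}(n-m)+N_p(n).$$
Here $w_i(m)\le C_i12^m$ counts planar pieces, and $N_p$ collects the remaining cases.

We claim that $N_p(n)=o(Q_h(n))$. Fill the boundaries with fixed planar pieces, which changes $n$ by $O(1)$. If a cross-cap is removed, the count is $O(Q_{h-1}(n))$. If a handle is removed, it is $O(nQ_{h-2}(n))$. Both are $O(Q_h(n)/n)$, by (11) and (12).

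In the last case the map splits into two components of positive Euler genus. Their numbers of vertices have sum of order $n$, so by (4) the count is at most
$$\frac Cn\sum U_{h_1}(n_1)\,U_{h_2}(n_2).$$
Joining the two roots by an edge gives, injectively, a one-face map rooted at a bridge of its core. The claim follows from (14).

A core of rank $h$ has at least $h$ edges. The identity in (11) thus gives $U_h(n'-1)\le z_+U_h(n')$ for all $n'\le n+O(1)$, with some $z_+<1/12$. This permits dominated convergence in the sum over $m$. By (11) and induction on $p$, we get $W_p(n)/Q_h(n)\to c_p$, where
$$c_1=1,\qquad c_p=zc_{p+1}+2\sum_{i=0}^{p-2}c_{p-1-i}\sum_mw_i(m)z^m .\tag{15}$$
Hence $P(\mathbf e\subset\mathbf q)\to c_pz^{|\mathbf e|}$.

By [8], $P(\mathbf e\subset\mathbb Q_\vartheta)=C_p\zeta^{|\mathbf e|}$ for some $\zeta$ and some $(C_p)$ with $C_1=1$. Take for $\mathbf e$ a single face containing a pendant edge, with a hole of perimeter $2$. Then $\{\mathbf e\subset\mathbf q\}$ is a local event, so $\zeta=\lim Q_h^+(n-1)/Q_h^+(n)=z$. Peeling one edge of $\mathbb Q_\vartheta$ shows that $(C_p)$ satisfies (15). Thus $C_p=c_p$.

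Finally, peel $\mathbb Q_\vartheta$ by a deterministic rule, filling in finite holes, until the ball of a given radius is revealed. This stops almost surely, at some $\mathbf e$. Because $\mathbf q$ is not planar, the events $\{\mathbf e\subset\mathbf q\}$ for the possible final values of $\mathbf e$ are disjoint. Their limiting probabilities sum to $1$. The law of the ball therefore converges. ∎

### 6.2 Proof of Theorem 3

Couple $(\mathbf q,x)$ with $\mathbf u$, so that $d(x,\cdot)=\ell-\min\ell+1$. Write $\operatorname{ecc}(x)=\max_wd(x,w)$. Fix a small $\delta$, and take $\eta$ small in terms of $\delta$. In expressions $C\delta$, the constant is absolute. Note that $1+1/\omega=o(L)$.

**Volumes of balls.** Let $v=n/h^{1+\delta}$ and $R=2/\omega+3$. We claim that, with probability tending to $1$, every ball of radius $R$ contains at least $v$ vertices.

This is trivial if $v\le1$. Otherwise, cover the face of $\mathbf u$ by $O(h^{1+\delta/2})$ intervals of length $n/h^{1+\delta/2}$. By Lemma 3 with a large $p$, with probability tending to $1$, the labels oscillate by at most $1/\omega$ on every interval of this length. By Hoeffding's inequality, each interval of the cover also contains at least $v$ up-steps, hence $v$ distinct vertices. The claim follows from (3). We work on this event from now on.

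**Upper bounds.** The quantity $\Phi(\mathbf u)$ is the average of $\phi(d(x,e)-d(x,e'))$ over pairs of edges. If $\operatorname{ecc}(x)\ge D$, then
$$\Phi(\mathbf u)\ge c(v/n)^2\phi(D-2R-2).$$
If $\operatorname{diam}\mathbf q\ge D$, then at least $v$ vertices have eccentricity at least $D-R$, so
$$E[\Phi(\mathbf u)\mid\mathbf q]\ge c(v/n)^3\phi(D-3R-2).$$
By Proposition 4 and Markov's inequality, with probability tending to $1$,
$$\operatorname{ecc}(x)\le(2+C\delta)L,\qquad\operatorname{diam}\mathbf q\le(3+C\delta)L.\tag{16}$$

**Radius and typical distance.** In a good core, at least $r$ trees are rooted at a label in $W$. By Lemma 4 and (7), except with probability $O(e^{-h^{\delta/2}})$, one of them rises $(1-\delta)L$ above its root and one descends $(1-\delta)L$ below its root. In that case $\operatorname{ecc}(x)\ge(2-3\delta)L$.

By Markov's inequality, with probability tending to $1$, fewer than $v$ vertices violate this bound. Every vertex is then within distance $R$ of one that satisfies it, so
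$$\min_u\operatorname{ecc}(u)\ge(2-4\delta)L.\tag{17}$$
With (16), this proves the statement on the radius.

It also shows that both $\max\ell$ and $\min\ell$ lie at distance $(1+O(\delta))L$ from $W$. By Lemma 6, $\ell(y)$ is within $K/\omega$ of $W$ with probability $1-O(\eta)$. This proves the statement on $d(x,y)$.

**Diameter.** By Lemma 4 and (6), on a good core,
$$E\sum_{\mathbf t}\sum_{c,c'\in\mathbf t}e^{\lambda(\ell(c)-\ell(c'))}\le C_\delta\,r\omega^{-6}\le C_\delta\,n^2/h .$$
Suppose that a tree both rises by $(1-\delta)L$ and descends by $10\delta L$. By the oscillation bound above, it has at least $v$ corners with labels within $1/\omega$ of each extreme. It then contributes at least $cv^2h^{(1-2\delta)(1+9\delta)}$ to the sum, which is much larger than $n^2/h$. So, with probability tending to $1$, no such tree exists.

We can therefore find a tree $\mathbf t$, with root $o$, containing a vertex $u$ with $\ell(u)\ge\ell(o)+(1-\delta)L$, and whose labels all lie in
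$$[\ell(o)-10\delta L,\ \ell(o)+(1+C\delta)L].$$
By (3), all its vertices are within distance $(1+C\delta)L$ of $o$. By (17), there is a vertex $w$ with $d(o,w)\ge(2-4\delta)L$. This vertex is not in $\mathbf t$.

Consider an edge of $\mathbf q$ that leaves $\mathbf t$ from a corner $c$ of a vertex other than $o$. By Proposition 1(b), the labels between $c$ and one end of the contour interval of $\mathbf t$ are all at least $\ell(c)$. By (3), $d(c,o)\le10\delta L+2$.

A geodesic from $u$ to $w$ must therefore pass within distance $10\delta L+2$ of $o$. Hence
$$d(u,w)\ge d(u,o)+d(o,w)-20\delta L-4\ge(3-C\delta)L .$$
With (16), and since $\delta$ is arbitrary, the proof is complete. ∎
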